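\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[headings]{fullpage}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\hZ}{\widehat{\mathbb Z}}
\newcommand{\dH}{\mathcal H}
\newcommand{\dO}{\mathcal O}
\newcommand{\dP}{\mathcal P}
\newcommand{\dV}{\mathcal V}
\newcommand{\dX}{\mathcal X}
\newcommand{\dY}{\mathcal Y}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

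\begin{document}

\title[Isogenies in higher weight]{Lattices in the cohomology of smooth projective varieties\\[1ex] Isogenies in higher weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
\noindent\small {\bf Abstract} --- We show that every $\bZ$-lattice with a semisimple endomorphism whose eigenvalues are Weil $q^n$--numbers is, at all primes $\ell\nmid q$ at once, a direct summand of the $n$-th \'etale cohomology of a smooth projective variety over $\bF_q$. In characteristic zero we show that every Galois stable lattice in the rational cohomology of a smooth projective variety is a direct summand of the integral cohomology, modulo torsion, of another one. In weight one both facts come from isogenies of abelian varieties. In higher weight we replace isogenies by gerbes, whose finite groups are found by strict hyperbolization.
\end{quotation}

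\setcounter{tocdepth}{1}{\scriptsize\tableofcontents}

\section{Introduction}

\subsection{}
Fix a power $q$ of a prime $p$ and put $\hZ'=\prod_{\ell\neq p}\bZ_\ell$. By a \emph{Weil $q^n$--number} we mean an algebraic integer all of whose conjugates in $\bC$ have absolute value $q^{n/2}$. The base change of a variety $X$ to an algebraic closure is written $\ov X$.

In degree one, two facts tell us which Frobenius modules come from geometry. Honda's theorem \cite{Ta} supplies the eigenvalues. Isogenies supply the lattices: if $A$ is an abelian variety over $\bF_q$, then each Frobenius stable lattice commensurable with $\rH^1(\ov A,\hZ')$ is the first cohomology of an abelian variety isogenous to $A$. Both facts are reflected in the descriptions of categories of abelian varieties by lattices due to Deligne \cite{De1} in the ordinary case and to Centeleghe and Stix \cite{CS1} over $\bF_p$ (see \cite{CS2} and \cite{Ry} for larger fields).

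\subsection{}
The first fact persists in degree $n\geq 2$, as one sees by extracting $n$-th roots of Weil numbers. The second has no evident analogue, since a variety cannot be divided by a finite subgroup of $\rH^n(\ov X,\bQ_\ell/\bZ_\ell)$. Theories of integral motives, such as those of \cite{De3}~\S1 and \cite{MR}, adjoin the missing lattices by definition. One is left with the question of whether these lattices belong to any variety.

Abelian varieties do not suffice. The lattice
\[
\bZ_3[F]/(F^2+F+25)
\]
is not a direct summand of $\rH^2(\ov A,\bZ_3)$ for any abelian variety $A$ over $\bF_5$, although the eigenvalues of $F$ occur in the square of an elliptic curve (see Proposition~\ref{prop:example}). Our first result, proven in Section~\S\ref{sec:proofone}, is that smooth projective varieties do suffice.

\begin{thm}\label{thm:finite}
Let $n\geq 1$. Let $T$ be a free $\bZ$-module of finite rank with an endomorphism $F$ that is semisimple over $\bQ$ and has only Weil $q^n$--numbers as eigenvalues. Then there is a smooth, projective, geometrically connected variety $Y$ over $\bF_q$ of dimension $n+1$ such that
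\[
(T\otimes\hZ',F)
\]
is isomorphic to a direct summand of $\rH^n(\ov Y,\hZ')$ with its geometric Frobenius.
\end{thm}

The condition on the eigenvalues is necessary by the Weil conjectures, and semisimplicity is conjectured to be necessary.

\subsection{}
The method is not limited to the cohomology of abelian varieties. Let $k$ be a subfield of $\bC$ and $X$ a smooth projective $k$-scheme. We abbreviate $\rH^n(X)=\rH^n(X(\bC),\bQ)$. A finitely generated subgroup $L\subset\rH^n(X)$ is called \emph{Galois stable} if $L\otimes\hZ$ is stable under $\Gal(\ov k/k)$, acting through the comparison with \'etale cohomology. This is no condition when $k=\bC$. The following is proven in Section~\S\ref{sec:prooftwo}.

\begin{thm}\label{thm:zero}
Let $n\geq 1$, let $X$ be smooth and projective over $k\subseteq\bC$, and let $L\subset\rH^n(X)$ be a Galois stable lattice of full rank. Then there are a smooth, projective, geometrically connected variety $Y$ over $k$ of dimension $n+1$ and maps
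\[
L\longrightarrow \rH^n(Y(\bC),\bZ)/\tors\longrightarrow L
\]
with composite the identity, which are morphisms of Hodge structures and become Galois equivariant after $-\otimes\hZ$.
\end{thm}

So whether a Hodge structure or a Galois representation is a summand of the cohomology of a variety can be decided rationally.

\begin{cor}\label{cor:zero}
Let $n\geq 1$.
\begin{enumerate}
\item Let $L$ be a torsion free integral Hodge structure. If $L\otimes\bQ$ embeds in $\rH^n(X)$ for some smooth projective complex variety $X$, then $L$ is a direct summand of $\rH^n(Y(\bC),\bZ)$ for some smooth projective complex variety $Y$.
\item Let $X$ be smooth and projective over $k\subseteq\bC$, and let $V$ be a direct summand of the Galois representation $\rH^n(\ov X,\bQ_\ell)$. Then every stable $\bZ_\ell$-lattice in $V$ is a direct summand of $\rH^n(\ov Y,\bZ_\ell)/\tors$ for some smooth projective $Y$ over $k$.
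\end{enumerate}
\end{cor}

\subsection{}
Suppose that $L$ contains $\rH^n(X,\bZ)$ with finite index. A map $\dY\to X$ that is an isomorphism on rational cohomology realizes $L$ if it meets two opposite demands. Certain classes in $\rH^n(X,\bZ/N)$ must vanish on $\dY$, so that $L$ becomes integral. And the homology classes in the dual lattice $L^\vee$ must lift to $\dY$, so that nothing else becomes integral. Killing classes is easy. The difficulty is to kill no others.

We therefore begin with the homology classes. Assume that $X$ is aspherical. In Section~\S\ref{sec:groups} we represent generators of $L^\vee$ by aspherical complexes whose fundamental groups are good in the sense of Serre. The classes to be killed vanish on these complexes, and by goodness they already vanish on a finite quotient of the fundamental group. This finite group defines a gerbe $\dY\to X$ to which the complexes lift by construction. Finally the stack $\dY$ is traded for a variety.

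Over $\bF_q$ we may take $X$ to be an abelian variety, see Section~\S\ref{sec:finite}. A general variety only has an aspherical open subset. In Section~\S\ref{sec:zero} we pass from there to a proper stack by extracting roots of the boundary divisors.

\subsection{}
The idea of replacing a space by an aspherical one without losing homology is due to Kan and Thurston \cite{KT}. We need groups with many finite quotients, and we take them from the strict hyperbolization of Charney and Davis \cite{CD} and the theorem of Lafont and Ruffoni \cite{LR}. Projective varieties that imitate classifying spaces go back to Godeaux and Serre \cite{Se1}. Atiyah and Hirzebruch \cite{AH} used them to produce torsion classes, whereas we use them to change the torsion free quotient. Our variant for stacks follows Kresch and Vistoli \cite{KV}. In weight two, the effect of a Brauer class on a lattice is familiar from twisted K3 surfaces (cf.~\cite{HS}), and gerbes with abelian band are enough there.

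\subsection{}
In three respects the results fall short of the theory in weight one. Theorem~\ref{thm:finite} does not prescribe the crystalline lattice at $p$, which the functor of \cite{CS1} does record. The variety $Y$ has more cohomology than the given lattice. And we realize objects only: we do not claim that maps of lattices are induced by integral algebraic cycles.

\section{Killing cohomology classes with finite groups}
\label{sec:groups}

In this section $n\geq 2$.

\subsection{Good groups}
A group $\Gamma$ with profinite completion $\widehat\Gamma$ is \emph{good} if
\[
\rH^i(\widehat\Gamma,M)\longrightarrow\rH^i(\Gamma,M)
\]
is bijective for all $i$ and all finite $\Gamma$-modules $M$. Subgroups of finite index in good groups are good, by Shapiro's lemma. Iterated extensions of finitely generated free groups are good (cf.~\cite{Se2}, I~\S2.6). A free product of two finitely generated good groups is good as well. Indeed, the map above is always bijective for $i\leq 1$, and for $i\geq2$ both sides decompose according to the two factors (cf.~\cite{NSW}, IV~\S1).

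By a \emph{closed $n$-pseudomanifold} we mean a finite simplicial complex in which each simplex lies in an $n$-simplex and each $(n-1)$-simplex lies in exactly two. We use the following result from geometric group theory.

\begin{thm}[Charney--Davis, Lafont--Ruffoni, Schreve]\label{thm:hyp}
For every closed $n$-pseudomanifold $K$ there are a finite complex $\dH(K)$ and a continuous map $\dH(K)\to K$ with the following properties.
\begin{enumerate}
\item The map is surjective on integral homology.
\item Each connected component of $\dH(K)$ is aspherical.
\item The fundamental group of each component is good.
\end{enumerate}
\end{thm}

Here $\dH(K)$ is the strict hyperbolization of $K$, and (1) and (2) are proven in \cite{CD}~\S7. The main theorem of \cite{LR} says that the groups in (3) are virtually compact special. Such groups are good by \cite{Sc}, see also \cite{MZ}~\S3.

\subsection{Good groups that carry given homology classes}

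\begin{prop}\label{prop:carry}
Let $\pi$ be a group and $a_1,\ldots,a_s\in\rH_n(\pi,\bZ)$. There are a finitely generated good group $\Gamma$ and a homomorphism $\varphi:\Gamma\to\pi$ such that the following holds.
\begin{enumerate}
\item Each $a_j$ lies in the image of $\rH_n(\Gamma,\bZ)$.
\item Let $M$ be an abelian group with trivial action. If $z\in\rH^n(\pi,M)$ satisfies $\langle z,a_j\rangle=0$ for all $j$, then $\varphi^*z=0$.
\end{enumerate}
\end{prop}

\begin{proof}
We may discard those $a_j$ that are zero. Represent $a_j$ by a singular cycle in the classifying space $B\pi$, and glue its simplices along cancelling pairs of faces. After two barycentric subdivisions we obtain an oriented closed $n$-pseudomanifold $K_j$ and a map $K_j\to B\pi$ that sends the fundamental class to $a_j$ (cf.~\cite{Ha}~\S2.1).

Since $B\pi$ is connected, we may replace $K_j$ by the oriented connected sum of its components. Any two $n$-simplices are then joined by a chain of $n$-simplices in which neighbours share an $(n-1)$-face. Hence every simplicial $n$-cochain is cohomologous to one supported on a single simplex, and evaluation on the fundamental class is an isomorphism
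\[
\rH^n(K_j,M)\xrightarrow{\sim}M.
\]
In particular, a class $z$ as in (2) vanishes on $K_j$.

Let $\Gamma$ be the free product of the fundamental groups of all components of all the $\dH(K_j)$. It is finitely generated and good. The maps $\dH(K_j)\to K_j\to B\pi$ and a choice of paths define $\varphi$. The wedge of the components is a classifying space for $\Gamma$, so in degree $n$ the homology and cohomology of $\Gamma$ are the direct sums of those of the $\dH(K_j)$. Now (1) follows from Theorem~\ref{thm:hyp}(1), and (2) follows from the vanishing of $z$ on each $K_j$.
\end{proof}

\subsection{Passing to a finite quotient}
The normal subgroup in the next lemma serves to keep track of Galois actions.

\begin{lem}\label{lem:finite}
Let $Q$ be a finite group, $Q_0$ a normal subgroup, and $M$ a finite $Q$-module. Let $\Gamma$ be a finitely generated good group and $\psi:\Gamma\to Q_0$ a homomorphism. Let $Z\subseteq\rH^n(Q_0,M)$ be a subset such that
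\[
\psi^*(g\cdot z)=0\qquad\text{for all $z\in Z$ and $g\in Q$.}
\]
Then there is a surjection of finite groups $Q'\to Q$ such that, writing $Q'_0$ for the preimage of $Q_0$, the map $\psi$ lifts to $\Gamma\to Q_0'$ and all $z\in Z$ vanish in $\rH^n(Q_0',M)$.
\end{lem}

\begin{proof}
Extend $\psi$ to a surjection $\Gamma_1=\Gamma*\Phi\to Q$ with $\Phi$ free of finite rank, and let $\Gamma_0\subseteq\Gamma_1$ be the preimage of $Q_0$. This is a normal subgroup of finite index that contains $\Gamma$. By Kurosh's theorem it is the free product of a free group and finitely many conjugates $\gamma\Gamma\gamma^{-1}$. As $n\geq2$, we have
\[
\rH^n(\Gamma_0,M)=\bigoplus_\gamma\rH^n(\gamma\Gamma\gamma^{-1},M).
\]
If $g\in Q$ is the image of $\gamma$, conjugation identifies the $\gamma$-component of the pullback of $z$ with $\psi^*(g^{-1}\cdot z)$. Therefore each $z\in Z$ vanishes on $\Gamma_0$.

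The group $\Gamma_0$ is good, so $z$ vanishes on $\widehat\Gamma_0$, and thus on a finite quotient of $\Gamma_0$. Since $Z$ is finite, there is a normal subgroup $\Gamma_2\subseteq\Gamma_1$ of finite index, contained in the kernel of $\Gamma_1\to Q$, such that all of $Z$ vanishes on $\Gamma_0/\Gamma_2$. We take $Q'=\Gamma_1/\Gamma_2$.
\end{proof}

\section{Varieties over finite fields}
\label{sec:finite}

\subsection{Finite extensions of the Tate module}
Let $A$ be an abelian variety of dimension $g$ over $\bF_q$. We set
\[
\Lambda=\prod_{\ell\neq p}T_\ell(A),\qquad G=\Gal(\ov\bF_q/\bF_q),\qquad \Pi=\Lambda\rtimes G.
\]
Then $\Pi$ is the Galois group of $\wt A\to A$, where $\wt A$ is the limit of the multiplication maps $\ov A\to\ov A$ by integers prime to $p$. For $N$ prime to $p$, the scheme $\wt A$ has no higher cohomology with coefficients in $\bZ/N$. We put
\[
H=\rH^n(\ov A,\hZ')=\rH^n(\Lambda,\hZ'),
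\]
and denote $\hZ'$-duals by $(-)^\vee$, so that $H^\vee=\bigwedge^n\Lambda$. The profinite groups in this section have finite cohomology with finite coefficients. Their continuous cohomology with profinite coefficients is therefore computed by inverse limits.

\begin{prop}\label{prop:extension}
Let $n\geq2$, and let $L\subset H\otimes\bQ$ be a $G$-stable $\hZ'$-submodule that contains $H$ with finite index. There are a finite quotient $Q$ of $\Pi$ and a surjection of finite groups $Q'\to Q$ with the following property. Put
\[
\wt\Pi=\Pi\times_QQ',\qquad \wt\Lambda=\Lambda\times_QQ',
\]
so that $\wt\Pi/\wt\Lambda=G$. Then the $G$-module $\rH^n(\wt\Lambda,\hZ')$ is isomorphic to the direct sum of $L$ and a torsion module.
\end{prop}

\begin{proof}
The $G$-module $M=H^\vee/L^\vee$ is finite. The identity of $H^\vee$ is a $G$-invariant element of
\[
\rH^n(\Lambda,H^\vee)=\Hom(H^\vee,H^\vee).
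\]
Because $G$ has cohomological dimension one, it is the restriction of a class $\iota\in\rH^n(\Pi,H^\vee)$. Let $z\in\rH^n(\Pi,M)$ be the image of $\iota$. Choose a finite quotient $Q$ of $\Pi$ such that $M$ is a $Q$-module and $z$ is inflated from a class $z_Q\in\rH^n(Q,M)$.

Let $\pi\simeq\bZ^{2g}$ be the subgroup of $\Lambda$ spanned by a $\hZ'$-basis. Then $\rH_n(\pi,\bZ)=\bigwedge^n\pi$ is dense in $H^\vee$. Choose generators $a_1,\ldots,a_s$ of its intersection with the open submodule $L^\vee$. They generate $L^\vee$ over $\hZ'$. Let $\varphi:\Gamma\to\pi$ be as in Proposition~\ref{prop:carry}. The restriction of $z$ to $\pi$ sends a homology class to its image in $M$, so it is zero on each $a_j$. Thus $z_Q$ vanishes on $\Gamma$. Lemma~\ref{lem:finite} with $Q_0=Q$ now gives $Q'\to Q$ such that
\begin{enumerate}
\item[(a)] the class $z$ vanishes on $\wt\Pi$,
\item[(b)] the homomorphism $\Gamma\to\pi\subset\Lambda$ lifts to $\wt\Lambda$.
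\end{enumerate}

By (a) and the sequence $0\to L^\vee\to H^\vee\to M\to0$, the inflation of $\iota$ to $\wt\Pi$ comes from $\rH^n(\wt\Pi,L^\vee)$. Restricting a preimage to $\wt\Lambda$, we obtain a $G$-invariant element of
\[
\rH^n(\wt\Lambda,L^\vee)=\Hom\big(L,\rH^n(\wt\Lambda,\hZ')\big).
\]
This is a $G$-equivariant map $\sigma:L\to\rH^n(\wt\Lambda,\hZ')$ whose restriction to $H$ is the inflation map.

The surjection $\wt\Lambda\to\Lambda$ has finite kernel. By the Hochschild--Serre spectral sequence, inflation becomes bijective after $-\otimes\bQ$. Its inverse defines a $G$-equivariant map
\[
\rho:\rH^n(\wt\Lambda,\hZ')\longrightarrow H\otimes\bQ
\]
whose kernel is the torsion submodule. Choose $b_j\in\rH_n(\Gamma,\bZ)$ with image $a_j$. By (b) we can restrict any $y\in\rH^n(\wt\Lambda,\hZ')$ to $\Gamma$, and
\[
\langle\rho(y),a_j\rangle=\langle y|_\Gamma,b_j\rangle\in\hZ'.
\]
Since the $a_j$ generate $L^\vee$, the map $\rho$ takes values in $L$. The composite $\rho\sigma$ is the identity on $H$, hence on $L$. This proves the proposition.
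\end{proof}

\subsection{From groups to varieties}
We use the Godeaux--Serre construction in the following form. For every finite group $Q'$ and every $d\geq1$ there are a representation $V$ of $Q'$ over $\bF_q$ and a smooth complete intersection $W\subset\bP(V)$ of dimension $d$ that is stable under $Q'$ and on which $Q'$ acts freely. This is \cite{Se1}, Proposition~15, where over a finite field the hypersurface sections of $\bP(V)/Q'$ are provided by Poonen's Bertini theorem \cite{Po}.

\begin{lem}\label{lem:serre}
Let $Q$ be a finite quotient of $\Pi$, let $Q'\to Q$ be a surjection of finite groups, and define $\wt\Pi$ and $\wt\Lambda$ as above. There is a smooth, projective, geometrically connected variety $Y$ over $\bF_q$ of dimension $n+1$ with a $G$-equivariant isomorphism
\[
\rH^n(\ov Y,\hZ')\simeq\bigoplus_{j\geq0}\rH^{n-2j}(\wt\Lambda,\hZ')(-j).
\]
\end{lem}

\begin{proof}
Let $A'\to A$ be the Galois cover with group $Q$, and let $Q'$ act on $A'$ through $Q$. Take $W$ as above with $d=n+1$, and put
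\[
Y_1=(A'\times W)/Q'.
\]
This is smooth and projective over $\bF_q$. The scheme $\wt A\times_{\ov\bF_q}\ov W$ is a connected Galois cover of $Y_1$ with group $\wt\Pi$, and of $\ov Y_1$ with group $\wt\Lambda$. In particular $\ov Y_1$ is connected. Since $\wt A$ is acyclic, for $N$ prime to $p$ we have a spectral sequence
\[
\rH^i\big(\wt\Lambda,\rH^j(\ov W,\bZ/N)\big)\Longrightarrow\rH^{i+j}(\ov Y_1,\bZ/N).
\]
By weak Lefschetz, the powers of the hyperplane class $h$ form a basis of the cohomology of $\ov W$ in degrees at most $n$. The class $h$ comes from $Y_1$, because $\dO(1)$ is $Q'$-linearized. So the differentials leaving the rows $j\leq n$ vanish, and $(x_j)\mapsto\sum_j x_jh^j$ is an isomorphism
\[
\bigoplus_{j\geq0}\rH^{n-2j}(\wt\Lambda,\bZ/N)(-j)\xrightarrow{\sim}\rH^n(\ov Y_1,\bZ/N).
\]
We pass to the limit over $N$. Finally we cut $Y_1$ down to dimension $n+1$ by smooth hypersurface sections, using \cite{Po} again. By weak Lefschetz this does not change $\rH^n$.
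\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}
\label{sec:proofone}

Let $P$ be the characteristic polynomial of $F$. The roots of $P(x^n)$ are Weil $q$--numbers. By Honda's theorem (cf.~\cite{Ta}, Th\'eor\`eme~1) there is an abelian variety $B$ over $\bF_q$ whose Frobenius polynomial is divisible by $P(x^n)$. Put $A=B^n$. Then $\rH^n(\ov A,\bQ_\ell)$ contains $\rH^1(\ov B,\bQ_\ell)^{\otimes n}$. Therefore Frobenius acts on it with characteristic polynomial $PP'$, where $P'\in\bZ[x]$ is monic and independent of $\ell$. The action is semisimple, as it is so on $\rH^1(\ov A,\bQ_\ell)$.

Let $T'$ be the direct sum of the modules $\bZ[F]/(f)$, where $f$ runs through the irreducible factors of $P'$ with multiplicity. For each $\ell\neq p$ there is an isomorphism of Frobenius modules
\[
(T\oplus T')\otimes\bQ_\ell\simeq\rH^n(\ov A,\bQ_\ell).
\]
Let $f_0$ be the product of the distinct irreducible factors of $PP'$. If $\ell$ does not divide the discriminant of $f_0$, then $\bZ_\ell[F]/(f_0)$ is a product of discrete valuation rings. We may then choose the isomorphism so that it identifies $(T\oplus T')\otimes\bZ_\ell$ with $\rH^n(\ov A,\bZ_\ell)$. For the finitely many other $\ell$ we scale it so that the first lattice contains the second. We obtain a Frobenius stable, hence $G$-stable, module
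\[
L\simeq(T\oplus T')\otimes\hZ'
\]
that contains $H$ with finite index. It is enough to realize $L$.

If $n\geq2$, this is done by Proposition~\ref{prop:extension} and Lemma~\ref{lem:serre}. If $n=1$, the submodule $L^\vee\subseteq\Lambda$ defines an isogeny $A_1\to A$ with $\rH^1(\ov A_1,\hZ')=L$, and we take for $Y$ a smooth complete intersection surface in $A_1\times\bP^2$. \qed

\subsection{Abelian varieties are not enough}
Let $\alpha$ and $\beta$ be the roots of $x^2-3x+5$. They are the Frobenius eigenvalues of an ordinary elliptic curve over $\bF_5$, and their squares are the roots of $x^2+x+25$.

\begin{prop}\label{prop:example}
There is no abelian variety $A$ over $\bF_5$ such that $T=\bZ_3[F]/(F^2+F+25)$ is a direct summand of the Frobenius module $\rH^2(\ov A,\bZ_3)$.
\end{prop}

\begin{proof}
Both $\alpha$ and $\beta$ lie in $\bZ_3$, and $\alpha^2-\beta^2$ has valuation one. Thus
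\[
T=\{(x,y)\in\bZ_3^2\ ;\ x\equiv y\bmod 3\},
\]
with $F$ acting by $(\alpha^2,\beta^2)$. The eigenvectors $v_+=(3,0)$ and $v_-=(0,-3)$ are congruent modulo $3T$. The two coordinate functions $u_+$ and $u_-$ are congruent modulo $3$, and $u_+(v_+)=3$.

Suppose that $A$ exists, and put $E=\rH^1(\ov A,\bZ_3)$. Since $2$ is invertible, $T$ is a direct summand of $E\otimes E$. We regard $v_\pm$ as elements of $E\otimes E$ and $u_\pm$ as linear forms on it. If a product of two Weil $5$--numbers equals $\alpha^2$, then both have the same valuations as $\alpha$, because $\alpha$ and $\beta$ are coprime. By Kronecker's theorem both are multiples of $\alpha$ by roots of unity. The same holds for $\beta$.

Write $E\otimes\bQ=V_+\oplus V_-\oplus V_0$, where $V_+$ and $V_-$ collect the eigenvalues that agree with $\alpha$ and with $\beta$, respectively, up to roots of unity. Let $E_\pm=E\cap V_\pm$, and let $E'_\pm$ consist of the linear forms on $E$ that vanish on $V_\mp\oplus V_0$. These are saturated submodules of $E$ and of its dual, and by the above
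\[
v_\pm\in E_\pm\otimes E_\pm,\qquad u_\pm\in E_\pm'\otimes E'_\pm.
\]
Denote reduction modulo $3$ by a bar, and put $I=\ov E_+\cap\ov E_-$ and $J=\ov E{}'_+\cap\ov E{}'_-$. The congruences give $\ov v_+\in I\otimes I$ and $\ov u_+\in J\otimes J$. Hence
\[
v_+=\sum_i x_i\otimes y_i+3w,
\]
where $x_i,y_i\in E_+$ reduce into $I$ and $w\in E_+\otimes E_+$. Now $\ov E{}'_+$ kills $I\subseteq\ov E_-$, so $9$ divides each $u_+(x_i\otimes y_i)$. Likewise $J\subseteq\ov E{}'_-$ kills $\ov E_+$, so $3$ divides $u_+(w)$. Thus $9$ divides $u_+(v_+)$, a contradiction.
\end{proof}

\section{Varieties in characteristic zero}
\label{sec:zero}

From now on $k$ is a subfield of $\bC$. For a variety or a Deligne--Mumford stack over $k$, homology and cohomology are those of its complex points.

\subsection{Aspherical open subsets}
We work in the category of motives over $k$ for absolute Hodge cycles. It is abelian and semisimple (cf.~\cite{DM}~\S6), and its morphisms respect Hodge structures and Galois actions. We write $h^n(X)$ for the motive with Betti realization $\rH^n(X)$.

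\begin{defi}
An \emph{aspherical pair} $(X,U)$ consists of a smooth projective $k$-scheme $X$ and a dense open $U\subseteq X$ such that every connected component of $U(\bC)$ is aspherical, with fundamental group an iterated extension of finitely generated free groups. A motive $M$ is \emph{visible on $(X,U)$ in degree $n$} if there is a morphism $M\to h^n(X)$ whose Betti realization, followed by restriction to $\rH^n(U,\bQ)$, is injective.
\end{defi}

\begin{lem}\label{lem:visible}
Let $n\geq1$, and let $X_0$ be smooth and projective over $k$. Then $h^n(X_0)$ is visible in degree $n$ on an aspherical pair $(X,U)$ such that $X$ is geometrically connected and $X\setminus U$ is a divisor with strict normal crossings.
\end{lem}

\begin{proof}
We first ignore the last two conditions and argue by induction on $n\geq0$. The motives that are visible in degree $n$ on some aspherical pair are closed under submotives, and under direct sums by means of disjoint unions. If $M$ is visible in degree $n-2$ on $(X,U)$, then $M(-1)$ is visible in degree $n$ on $(X\times E,U\times E)$ for any elliptic curve $E$. The motive $h^0(X_0)$ is visible on the finite scheme of components of $X_0$.

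Let $n\geq1$. For a finite extension $k'/k$ the motive $h^n(X_0)$ embeds in that of the $k$-scheme $X_0\otimes k'$. After such a replacement, Artin's theorem provides a dense affine open $U_0\subseteq X_0$ whose geometric components are towers of elementary fibrations (cf.~\cite{Ar}~\S3). Then $(X_0,U_0)$ is an aspherical pair. Let $D$ be a resolution of the divisor $X_0\setminus U_0$. By \cite{De2}, Corollaire~8.2.8, the kernel of restriction to $U_0$ is the image of the Gysin morphism
\[
h^{n-2}(D)(-1)\longrightarrow h^n(X_0).
\]
By semisimplicity this image embeds in $h^{n-2}(D)(-1)$, so it is visible by induction. It also has a complement in $h^n(X_0)$, which is visible on $(X_0,U_0)$. This completes the induction.

Given an aspherical pair $(X,U)$, take the Weil restriction of each connected component of $X$ from its field of constants to $k$, and let $X_1$ be the product of these. Define $U_1$ in the same way. Then $X_1(\bC)$ and $U_1(\bC)$ are the products of the connected components of $X(\bC)$ and $U(\bC)$. So $(X_1,U_1)$ is an aspherical pair with $X_1$ geometrically connected. The map
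\[
\rH^n(X)\longrightarrow\rH^n(X_1),\qquad (x_i)\longmapsto\sum_i\pr_i^*x_i,
\]
is induced by an algebraic correspondence over $k$, and its analogue for $U$ is injective since $n\geq1$. Thus we may replace $(X,U)$ by $(X_1,U_1)$. By resolution of singularities we may finally assume that the boundary has strict normal crossings.
\end{proof}

\subsection{Root stacks}
Let $(X,U)$ be as in Lemma~\ref{lem:visible}, with boundary components $D_1,\ldots,D_t$. For $m\geq1$ let
\[
\dX_m\longrightarrow X
\]
be the fibre product of the stacks of $m$-th roots of the $D_i$. It is a smooth proper Deligne--Mumford stack with coarse space $X$, and it contains $U$ as a dense open substack. By Abhyankar's lemma, a torsor over $U$ under a finite group of order dividing $m$ extends to $\dX_m$. The next lemma is well known, see \cite{CSST} for a much more general statement.

\begin{lem}\label{lem:root}
For all $i$ and $N\geq1$, restriction to $U$ gives an isomorphism
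\[
\varinjlim_m\rH^i(\dX_m,\bZ/N)\xrightarrow{\sim}\rH^i(U,\bZ/N),
\]
where the integers $m$ are ordered by divisibility.
\end{lem}

\begin{proof}
We compare the Leray spectral sequences over $X(\bC)$. At a point lying on $r$ boundary components, the map on stalks of higher direct images is
\[
\varinjlim_m\rH^j\big((\bZ/m)^r,\bZ/N\big)\longrightarrow\rH^j(\bZ^r,\bZ/N).
\]
It is bijective because $\bZ^r$ is good. As $X(\bC)$ is compact, its cohomology commutes with filtered colimits of sheaves, and the lemma follows.
\end{proof}

\subsection{Construction of the gerbe}
Given a surjection of finite groups $Q'\to Q$ and a $Q$-torsor over $\dX_m$, we form
\begin{equation}\label{eq:gerbe}
\dY=\dX_m\times_{BQ}BQ'.
\end{equation}
This is a gerbe over $\dX_m$. It is again smooth and proper with coarse space $X$, so that $\rH^n(\dY,\bQ)=\rH^n(X)$. We view $\rH^n(\dY,\bZ)/\tors$ as a lattice in $\rH^n(X)$.

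\begin{prop}\label{prop:gerbe}
Let $n\geq2$, and let $(X,U)$ be as in Lemma~\ref{lem:visible}. Let $\rH^n(X)=M\oplus M'$ be a decomposition such that $M'$ contains the kernel of restriction to $U$, and let $L$ be a Galois stable lattice of full rank in $M$. Then there is a stack $\dY$ of the form \eqref{eq:gerbe} such that $\rH^n(\dY,\bZ)/\tors$ is the direct sum of a rational multiple of $L$ and a lattice in $M'$.
\end{prop}

\begin{proof}
Identify the dual of $M$ with the annihilator of $M'$ in $\rH_n(X,\bQ)$. By assumption this space lies in the image of $\rH_n(U,\bQ)$. After scaling $L$, the dual lattice $L^\vee$ is therefore generated by the images of classes
\[
a_1,\ldots,a_s\in\rH_n(U,\bZ)=\rH_n(\pi,\bZ),\qquad\pi=\pi_1(U(\bC)).
\]
Let $\varphi:\Gamma\to\pi$ be as in Proposition~\ref{prop:carry}.

Choose $N\geq1$ with $NL\subseteq\rH^n(X,\bZ)/\tors$. Let $L_1$ be the preimage of $NL$ in $\rH^n(X,\bZ)$, and let $Z$ be the image of $L_1$ in $\rH^n(X,\bZ/N)$. The finite group $Z$ is stable under $\Gal(\ov k/k)$. Its elements are zero on each $a_j$, and so they vanish on $\Gamma$.

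Let $\Pi$ be the \'etale fundamental group of $U$, an extension of $\Gal(\ov k/k)$ by $\widehat\pi$. Since $\pi$ is good, we have
\[
\rH^n(U,\bZ/N)=\rH^n(\widehat\pi,\bZ/N),
\]
and conjugation by $\Pi$ on the right corresponds to the Galois action on the left. We can thus choose a finite quotient $Q$ of $\Pi$ such that, with $Q_0$ the image of $\widehat\pi$, the restriction to $U$ of each $z\in Z$ is inflated from some $z_0\in\rH^n(Q_0,\bZ/N)$. For $g\in Q$ the class $g\cdot z_0$ inflates to the restriction of a Galois conjugate of $z$. This conjugate lies in $Z$, so $g\cdot z_0$ vanishes on $\Gamma$. Lemma~\ref{lem:finite} gives a surjection $Q'\to Q$ such that $\Gamma\to Q_0$ lifts to $Q_0'$ and all the $z_0$ vanish on $Q'_0$.

For $m$ divisible by the order of $Q$, the $Q$-torsor over $U$ extends to $\dX_m$. Its geometric monodromy group is $Q_0$, so each $z_0$ defines a class in $\rH^n(\dX_m,\bZ/N)$. This class and the pullback of $z$ agree on $U$. By Lemma~\ref{lem:root} they agree on $\dX_m$, for all $z\in Z$, once $m$ is sufficiently divisible. Fix such an $m$ and define $\dY$ by \eqref{eq:gerbe}.

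By construction all $z\in Z$ vanish on $\dY$. Hence every element of $L_1$ becomes divisible by $N$ in $\rH^n(\dY,\bZ)$, and
\[
L\subseteq\rH^n(\dY,\bZ)/\tors.
\]
On the other hand, the part of $\dY(\bC)$ above $U(\bC)$ is a classifying space for $\pi\times_QQ'$, and $\varphi$ lifts to this group. So each $a_j$ lifts to $\rH_n(\dY,\bZ)$. It follows that every integral class on $\dY$ takes integer values on $L^\vee$. In other words, the projection onto $M$ along $M'$ maps $\rH^n(\dY,\bZ)$ into $L$. The two assertions together give the required decomposition.
\end{proof}

\subsection{From stacks to varieties}

\begin{lem}\label{lem:approx}
Let $\dY$ be of the form \eqref{eq:gerbe}. There are a smooth, projective, geometrically connected variety $Y$ over $k$ of dimension $n+1$, a morphism $f:Y\to\dY$, and a line bundle on $Y$ with first Chern class $h$, such that
\[
\bigoplus_{j\geq0}\rH^{n-2j}(\dY,\bZ)\longrightarrow\rH^n(Y,\bZ),\qquad(x_j)\longmapsto\sum_jh^jf^*x_j,
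\]
is an isomorphism.
\end{lem}

\begin{proof}
Let $\dV$ be the direct sum of the root line bundles of the $D_i$ and the vector bundle attached to the regular representation of $Q'$. The stabilizer of each geometric point of $\dY$ acts faithfully on the fibre of $\dV$. Consider the projective bundle
\[
\dP=\bP\big((\dV\oplus\dO)^{\oplus(n+2)}\big)\longrightarrow\dY.
\]
A nontrivial element of a stabilizer acts on the fibre of $(\dV\oplus\dO)^{\oplus(n+2)}$ with at least two distinct eigenvalues, each of multiplicity at least $n+2$. Therefore the points of $\dP$ with nontrivial stabilizer form a closed substack of codimension at least $n+2$. Let $P^\circ$ be its complement. As $\dP$ is smooth, restriction to $P^\circ$ is bijective on $\rH^n(-,\bZ)$.

The coarse space $P$ of $\dP$ is proper over $X$. A power of $\dO(1)$ descends to $P$ and is ample on the fibres of $P\to X$, so $P$ is projective. It contains $P^\circ$ as a smooth, geometrically connected open subvariety. Embed $P$ in a projective space, and let $Y$ be a general linear section of dimension $n+1$. We can choose it over $k$ because $k$ is infinite. Then $Y$ is contained in $P^\circ$, and it is smooth and projective.

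By the Lefschetz theorem for general linear sections of smooth quasi-projective varieties (cf.~\cite{GM}, II~\S1.2), the pair $(P^\circ(\bC),Y(\bC))$ is $(n+1)$-connected. So $Y$ is geometrically connected and
\[
\rH^n(Y,\bZ)=\rH^n(P^\circ,\bZ)=\rH^n(\dP,\bZ).
\]
The lemma now follows from the projective bundle formula.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zero}}
\label{sec:prooftwo}

If $n=1$, then $\rH^1(X)=\rH^1(A)$ for an abelian variety $A$ over $k$. After scaling, $L$ contains $\rH^1(A,\bZ)$ and so defines an isogeny $A_1\to A$ over $k$ with $\rH^1(A_1,\bZ)=L$. We take for $Y$ a smooth complete intersection surface in $A_1\times\bP^2$.

Let $n\geq2$. Rename the given scheme $X_0$, and choose $(X,U)$ as in Lemma~\ref{lem:visible}. We identify $M=h^n(X_0)$ with a submotive of $h^n(X)$. The kernel of restriction to $U$ is the image of a Gysin morphism, hence also a submotive, and it meets $M$ trivially. By semisimplicity it is contained in a submotive $M'$ complementary to $M$.

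Let $\dY$ be as in Proposition~\ref{prop:gerbe} and $Y$ as in Lemma~\ref{lem:approx}. The morphism $Y\to X$ and the class $h$ give a decomposition
\[
\rH^n(Y)=M\oplus M'\oplus\bigoplus_{j\geq1}\rH^{n-2j}(X)(-j)
\]
that respects Hodge structures and Galois actions. By the proposition and the lemma, $\rH^n(Y,\bZ)/\tors$ is the direct sum of its intersections with the summands, and its intersection with $M$ is a rational multiple of $L$. This proves the theorem. \qed

\begin{proof}[Proof of Corollary~\ref{cor:zero}]
(1) Polarizable rational Hodge structures are semisimple, so $L\otimes\bQ$ has a complement in $\rH^n(X)$. Choose a lattice $L'$ in it, and apply Theorem~\ref{thm:zero} with $k=\bC$ to $L\oplus L'$. Since $L$ is free, the resulting map to $\rH^n(Y,\bZ)/\tors$ lifts to $\rH^n(Y,\bZ)$.

(2) Let $T\subset V$ be a stable lattice, and choose a stable lattice $T'$ in a complement of $V$. There is a unique lattice $L\subset\rH^n(X)$ whose completion is $T\oplus T'$ at $\ell$ and agrees with that of $\rH^n(X,\bZ)/\tors$ at all other primes. It is Galois stable, and Theorem~\ref{thm:zero} applies to it.
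\end{proof}

\end{document}
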